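\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\sll}{\mathfrak{sl}_2}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\title{Classification of subgroups isomorphic to $\PSL_2(p)$ in $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
As a step towards the maximal subgroups of $E_8(q)$, we classify the subgroups $\PSL_2(p)$ of $E_8(\CC)$ with trivial centralizer, for all primes $p\ge7$. We obtain new maximal subgroups $\PGL_2(13)$, $\PGL_2(19)$ and $\PSL_2(29)$ of $E_8(q)$, and show that in good characteristic no maximal subgroup has socle $\PSL_2(7)$, $\PSL_2(11)$ or $\PSL_2(17)$. We also settle the case of defining characteristic.
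\end{abstract}
\maketitle

\section{Introduction}
The maximal subgroups of the sporadic groups are now all known \cite{DLP}. The last stage was to decide, for one small simple group after another, whether it embeds in the Monster with trivial centralizer, as Wilson \cite{Wilson} did for $\PSL_2(27)$. For the exceptional groups of Lie type the corresponding problem is solved, or nearly solved, in every type but $E_8$ (see \cite{CrF4,CrE7}). For $E_8(q)$ it is open even up to isomorphism (see \cite{BFL}). Earlier work \cite{LS99,LSsurvey,Lit,CST} leaves finitely many possible socles, most of them $2$-dimensional linear groups. In good characteristic, those over prime fields of order $p\ge7$ are
\medskip

\centerline{$\PSL_2(p)$ for $p=7,11,13,17,19,29,31,41,61$}\medskip
\noindent in characteristic other than $p$, and $\PSL_2(p)$ for $p<2624$ in characteristic $p$. The cases $p=31,41,61$ have been studied in \cite{CGL,Serre,GR31,GR41}, mostly by computer.

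Here we settle all these cases, in every characteristic $\ell\ge7$ that does not divide $p^2-1$. In characteristic $p$ no new maximal subgroup arises. This follows from a result about arbitrary reductive groups (Theorem~\ref{extend}). In the other characteristics, and over $\CC$, there are exactly $18$ classes of subgroups $\PSL_2(p)$ with trivial centralizer (Theorem~\ref{main}), with the following normalizers.
\begin{equation}\label{answer}
\begin{array}{c|ccccccc}
p&13&19&29&31&31&41&61\\\hline
\text{normalizer}&\PGL_2&\PGL_2&\PSL_2&\PGL_2&\PSL_2&\PSL_2&\PSL_2\\
\text{classes}&3&3&3&3&2&3&1
\end{array}
\end{equation}
The first three columns give maximal subgroups of $E_8(q)$ which appear to be new (Theorem~\ref{finite}). We do not treat $\PSL_2(p^a)$ with $a>1$. Our own arguments need no computer, although some results we quote, notably \cite{BT}, used one.

\section{Theoretical results}\label{theory}
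In this section $G$ is a connected reductive group over $k=\overline{\FF}_p$, with Lie algebra $\g$, and $p\ge7$. A subgroup is \emph{irreducible} if it lies in no proper parabolic subgroup, and \emph{completely reducible} if it is irreducible in some Levi subgroup. We write $L(i)$ and $T(i)$ for the simple and tilting $\SL_2$-modules, and $x(t)$, $h(t)$ for the usual unipotent and diagonal elements.

\subsection{Good homomorphisms}\label{good}
A homomorphism $\varphi:\SL_2\to G$ is \emph{good} if its weights on $\g$ are at most $2p-2$. We need the following facts, from \cite{Seitz,McN,Sob} and, for (d), \cite{LSvar}.
\begin{itemize}
\item[(a)] Each $u\in G$ of order $p$ is $\varphi(x(1))$ for a good $\varphi$. This $\varphi$ is unique up to conjugacy under $Q=R_u(C_G(u))$, and $C_G(u)=QC_G(\varphi)$. Its weights are given by the weighted Dynkin diagram of $u$.
\item[(b)] The elements $\varphi(x(t))$ depend only on $u$ and $t$, and lie in every parabolic subgroup containing $u$.
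\item[(c)] The image of $\varphi$ is completely reducible. A good homomorphism to a Levi subgroup is good for $G$. If $G$ is exceptional, then $\g$ is a tilting module for $\varphi$.
\item[(d)] If $G$ is simple, every completely reducible homomorphism $\SL_2\to G$ is a product of distinct Frobenius twists of commuting good homomorphisms.
\end{itemize}

Let $\rho:\SL_2(p)\to G$ be completely reducible. We show, by induction on $\dim G$, that it extends to a good homomorphism. Passing to a Levi subgroup and then to its simple factors, we may assume that $\rho$ is irreducible and $G$ is simple. The isogeny type does not matter, as $\SL_2(p)$ is perfect with trivial multiplier.

It is enough to find any extension $\psi$ to $\SL_2$. For choose one whose cocharacter $\psi\circ h$ is shortest, and apply (d). Removing the Frobenius twists does not alter the restriction to $\SL_2(p)$. It would shorten the cocharacter, since the cocharacters of the factors are orthogonal. So there are no twists, and $\psi$ is good.

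If $G$ is classical, the natural module is simple or an orthogonal sum of simple modules. These extend to $\SL_2$ together with their forms. So let $G$ be exceptional and adjoint. It suffices to place the image of $\rho$ in a proper connected reductive subgroup. In particular we may assume $\rho(-1)=1$, so that the image is $H\cong\PSL_2(p)$.

For any $H$-module $V$ and $\alpha\in\Hom_H(V,\g)$, the $G$-orbit of $\alpha$ is closed. Otherwise $H$ would normalize the optimal destabilizing parabolic subgroup \cite{Kempf}. Hence a non-zero $H$-fixed vector would be semisimple, with centralizer a proper Levi subgroup. Therefore $\g^H=0$.

\subsection{Finding a submodule $L(2)$}
Put $u=\rho(x(1))$. If $u$ is regular, Burness and Testerman \cite{BT} prove that $H$ lies in a connected subgroup $A_1$ or in a proper parabolic subgroup, and we are done. Suppose that $u$ is not regular. We claim that $\g$ has an $H$-submodule $L(2)$.

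Let $t$ generate $\FF_p^\times$, and take $\varphi$ as in (a). As $\rho(h(t))$ has order prime to $p$, we may conjugate $\varphi$ by $Q$ so that $\rho(h(t))=\varphi(h(t))c$, with $c\in C_G(\varphi)$ semisimple. Let $S$ be a maximal torus of $C_G(\varphi,c)$, and $M=C_G(S,c)^\circ$. Then $u$ is distinguished in $M$. Also $\Lie M$ is a direct summand of $\g$ on which the Borel subgroup of $\SL_2(p)$ acts through $\varphi$. By Green correspondence, any summand $L(0)$ or $L(2)$ of $\Lie M$ under $\varphi$ gives a summand of the same type of $\g$ under $H$. So there is no summand $L(0)$, and we may suppose there is no summand $L(2)$.

Assume first that $M$ has no factor $A_{p-1}$. Then $\Lie M$ is the direct sum of $\Lie S$ and the Lie algebras of the simple factors, so $S=1$. In each factor $u$ is distinguished and has no Jordan block of size $3$ on the Lie algebra. This forces $u$ to be regular in the factor, and the Coxeter number to be $p-1$. For exceptional factors this is read from \cite{Law95}. For classical factors, a Jordan block of size $n\notin\{1,p-1,p\}$ on the natural module gives a copy of $\sll$ on which the trace form is non-degenerate. Now $M\ne G$, so $M$ is obtained by deleting a node from the extended Dynkin diagram. None of these groups has all its Coxeter numbers equal to $p-1$.

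Otherwise $p=7$ and $M$ has a factor $A_6$. If $G=E_8$, then either $M=A_6A_1T_1$ and there is a summand $L(2)$, or $M=A_6T_2$. In the second case the Killing form is non-zero on $\Lie S$, giving a summand $L(0)$. If $G=E_7$, then $\g$ is a projective $H$-module \cite{Law95}. Suppose it has no submodule $L(2)$. Then it is a sum of $n$ projective covers of $L(4)$ and $19-2n$ Steinberg modules. So elements of orders $2$ and $3$ have centralizers of dimensions $57+2n$ and $57-2n$. But in $E_7$ these dimensions lie in $\{63,69,79\}$ and $\{43,49,67,79\}$. This proves the claim.

\subsection{From $L(2)$ to a subgroup $A_1$}
We now look for an invariant subalgebra $\sll$, as Craven \cite{CrL2} does in the smaller exceptional groups. Identify $L(2)$ with $\sll$. For $\alpha\in\Hom_H(\sll,\g)$ define $\alpha^2\in\Hom_H(\sll,\g)$ by $\alpha^2([y,z])=[\alpha y,\alpha z]$. Every self-morphism of a projective space has a fixed point. Hence there is $\alpha\ne0$ with $\alpha^2=0$ or $\alpha^2=\alpha$.

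We first exclude abelian submodules $\mathfrak a\cong L(2)$. A subalgebra of nilpotent elements lies in the nilradical of a Borel subalgebra \cite{LMT}. Since orbits are closed, the nilpotent parts of the elements of $\mathfrak a$ vanish. So $H$ normalizes the Levi subgroup $C_G(\mathfrak a)$, and $\mathfrak a$ lies in the Lie algebra of its centre. Thus $p=7$, and $H$ embeds in the Weyl group $W(E_8)$ so that the reflection representation has $L(2)$ as a constituent modulo $7$. The character must be $8$ or $3+\bar3+1+1$. An element of order $7$ fixes the plane orthogonal to an $A_6$, and the normalizer of this $A_6$ acts on the plane as a $2$-group. This excludes $8$. In the other case $H\le W(A_6)$, where it has an irreducible constituent of degree $6$.

So $\alpha$ is a homomorphism of Lie algebras, with image $\s$ say. It is restricted, since otherwise the elements $\alpha(y)^{[p]}-\alpha(y^{[p]})$ would form an abelian submodule $L(2)$.

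There are only finitely many closed $G$-orbits of restricted homomorphisms $\sll\to\g$. Indeed, by \cite{LMT} the invariants of $G$ and of $\mathrm{GL}(\g)$ define the same null cone in $\g^3$, so the first ring is finite over the second. And $\sll$ has only finitely many semisimple restricted modules of each dimension. Hence the connected group $\PGL_2=\operatorname{Aut}\sll$ preserves the orbit of $\alpha$. That is, $N=N_G(\s)$ induces $\PGL_2$ on $\s$.

As $N$ contains $H$, it is irreducible, and so reductive. Write $N^\circ=N_1C^\circ$, where $C=C_G(\s)$ and $N_1$ is of type $A_1$ and commutes with $C^\circ$. Centralizers are smooth \cite{BMRT}, so comparing dimensions gives $\Lie N=\s\oplus\Lie C$. Therefore $\s=\Lie N_1$. The normal subgroup $N_1$ is completely reducible \cite{BMR}, so (d) applies to it. Any twisted factor would lie in $C^\circ$ without commuting with $N_1$. So $N_1$ is good, and by (a) the order of $C/C^\circ$ divides $120$. Thus $H\le N^\circ$, and the induction is complete.

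\begin{theorem}\label{extend}
Let $G$ be a connected reductive group over $\overline{\FF}_p$, where $p\ge7$. Every completely reducible homomorphism $\SL_2(p)\to G$ extends to a good homomorphism $\SL_2\to G$.
\end{theorem}

\section{Strategy}\label{strategy}
From now on $G$ is the split group $E_8$, and $H=\PSL_2(p)$. Put $d=(p-1)/2$, and let $B=\langle x_0,s_0\rangle\cong p{:}d$ be a Borel subgroup of $H$, with $s_0x_0s_0^{-1}=x_0^r$. Let $\Lambda$ be the ring of Witt vectors of $k$. Let $K\cong\CC$ be an algebraic closure of its field of fractions, with valuation ring $\OO$.

Consider an embedding $\rho:H\to G(K)$ with $\g^H=0$. The supersoluble group $B$ normalizes a maximal torus. So if $p>7$, some element of the Weyl group has an eigenvalue of order $d$. Hence $d$ divides one of the degrees $2,8,12,14,18,20,24,30$ \cite{Spr}, and
$$p\in\{7,11,13,17,19,29,31,37,41,61\}.$$

We may conjugate $\rho$ into $G(\OO)$ (see \cite{Serre,GR31}). We may also assume that its reduction $\bar\rho$ is completely reducible. To achieve this, conjugate by a cocharacter of a minimal parabolic subgroup containing $\bar\rho(H)$, evaluated at an element of small positive valuation. By Theorem~\ref{extend}, $\bar\rho$ is the restriction of a good $\varphi$, which factors through $\PGL_2$. We call the class of $u=\bar\rho(x_0)$ the \emph{type} of $\rho$. It is an even class.

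In Section~\ref{types} we list the possible types. In Section~\ref{lifting} we count the lifts of $\bar\rho$. Lifting from characteristic $p$ by way of $B$ is the method of Serre \cite{Serre}, who applied it to the regular class. Finally, in Section~\ref{finale} we let the centralizer of $\bar\rho$ act on the lifts. As in the $13A$ case of \cite{Wilson}, the subgroups with trivial centralizer correspond to the regular orbits.

\section{Finding the types}\label{types}
\subsection{The Brauer tree}
Let $m_j$ be the multiplicity of the Weyl character of highest weight $2j$ in $\g$ under $\varphi$. Table~\ref{even} gives these numbers for the non-trivial even classes. They can be read from the weighted Dynkin diagrams, or from \cite{Law95} in large characteristic. For the distinguished classes it also gives $A=C_G(\varphi)$.

\begin{table}[ht]
\caption{The even classes of $E_8$. An entry $j^m$ means $m_j=m$.}\label{even}
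\small
$$\begin{array}{llc}
E_8&1,7,11,13,17,19,23,29&1\\
E_8(a_1)&1,5,7,9,11,13,14,17,19,23&1\\
E_8(a_2)&1,3,5,7,8,9,11^2,13,14,17,19&1\\
E_8(a_3)&1^2,4,5^2,7,8,9^2,11,13^2,14,17&S_2\\
E_8(a_4)&1,2,3,4,5^2,7^3,8,9^2,11^2,13,14&S_2\\
E_8(b_4)&1^2,2,3^2,5^3,6,7^2,8^2,9,10,11^2,13&S_2\\
E_8(a_5)&1^3,2,3,4,5^4,6^2,7^3,8,9,10,11^2&S_2\\
E_8(b_5)&1^4,2,3^2,4^3,5^3,7^3,8^3,9^2,11&S_3\\
E_8(a_6)&1^3,2,3^5,4^3,5^3,6^3,7^3,8,9^2&S_3\\
E_8(b_6)&1^4,2^4,3^5,4^3,5^6,6^2,7^3,8&S_3\\
E_8(a_7)&1^{10},2^{10},3^{10},4^6,5^4&S_5\\
D_7(a_1)&0,1^4,2^2,3^3,4^3,5^6,6,7^3,8^2,9\\
D_5+A_2&0,1^8,2^5,3^5,4^5,5^7,6^2,7
\end{array}$$
$$\begin{array}{ll@{\qquad}ll}
E_6&0^{14},1,4^7,5,7,8^7,11&D_4(a_1)+A_2&0^8,1^{28},2^{20},3^8\\
E_6(a_1)&0^8,1,2^7,3,4^7,5^2,6^6,7,8&A_4&0^{24},1^{11},2^{21},3^{11},4\\
A_6&0^6,1^5,2^3,3^{13},4^3,5^5,6^3&D_4&0^{52},1,3^{26},5\\
D_5&0^{21},1,2^8,3,4^7,5^9,7&D_4(a_1)&0^{28},1^{27},2^{25},3^2\\
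E_6(a_3)&0^{14},1^3,2^{15},3^8,4^8,5^2&2A_2&0^{28},1^{50},2^{14}\\
D_4+A_2&0^8,1^{14},2^7,3^{14},4^6,5&A_2&0^{78},1^{55},2\\
A_4+A_2&0^6,1^{18},2^{14},3^{13},4^3
\end{array}$$
\end{table}

Put $n_j=m_j-m_{2d-j}$ for $0\le j<d$. Since $\g_k$ is tilting,
\begin{equation}\label{tilt}
\g_k=\bigoplus_{j<d}L(2j)^{n_j}\oplus\bigoplus_{d\le j\le2d}T(2j)^{m_j}.
\end{equation}
For $d\le j<2d$, the module $T(2j)$ restricts to the projective cover of $L(4d-2j)$, while $T(4d)$ contains that of $L(0)$. Projective summands split off the lattice $\g_\OO$. As $\g_K^H=0$, we have $m_j=0$ for $j\ge2d$.

The Brauer tree of $H$ is a line, with vertices $\chi_0=1,\chi_1,\dots,\chi_d$. The last stands for the two exceptional characters. The edge from $\chi_{i-1}$ to $\chi_i$ is $L(2j_i)$, where
$$(j_1,\dots,j_d)=(0,\ d-1,\ 1,\ d-2,\ 2,\ \dots).$$
Let $c_i$ be the multiplicity of $\chi_i$ in the non-projective part of $\g_\OO$. Then
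\begin{equation}\label{tree}
c_0=0,\qquad c_i=n_{j_i}-c_{i-1}\ge0\quad(1\le i\le d).
\end{equation}
For $0<i<d$, the multiplicity of $\chi_i$ in $\g_K$ is $c_i+m_{2d-j_i}+m_{2d-j_{i+1}}$.

Applying (\ref{tree}) to Table~\ref{even} leaves the following types, and none for $p=37$. We abbreviate $E_8(a_i)$ to $a_i$ and $E_8(b_i)$ to $b_i$, and record the multiplicities of certain characters.
{\small
$$\begin{array}{r|l|l}
p&\text{characters}&\text{types}\\\hline
7&&a_7;\ A_4+A_2;\ D_4(a_1)+A_2\\
11&&a_7\\
13&\chi_1,\chi_3,\chi_5&a_5\,(3,3,2);\ b_6\,(3,2,3);\ D_5+A_2\,(2,3,3);\ a_7\,(0,6,10)\\
17&\chi_1,\chi_3,\chi_7&a_4\,(2,0,1);\ a_5\,(1,2,0);\ b_6\,(0,1,2);\ a_6\,(2,2,2)\\
19&\chi_2,\chi_4,\chi_8&a_3\,(2,1,3);\ a_4\,(1,3,2);\ b_5\,(3,2,1);\ a_6\,(1,1,1)\\
29&\chi_2,\chi_6,\chi_{10}&a_1\,(1,1,2);\ a_2\,(1,2,1);\ a_3\,(2,1,1);\ a_4\,(1,1,1)\\
31&\chi_3,\chi_{11}&E_8\,(2,0);\ a_4\,(0,2);\ a_1\,(1,1);\ a_2\,(1,1);\ a_3\,(2,2)\\
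41&&E_8;\ a_1;\ a_2\\
61&&E_8
\end{array}$$}

\subsection{Reducing to the distinguished classes}\label{galois}
For $p=7$, type $A_4+A_2$ would have $13$ constituents of degree $3$, which is impossible as $\g_K$ is self-dual. Type $D_4(a_1)+A_2$ gives $\dim\g^{x_0}=32$, whereas an element of order $7$ has centralizer of dimension at least $36$ \cite{Law05}.

Automorphisms of $K$ permute the embeddings and preserve the isomorphism types of their centralizers. The character $\chi_{2i-1}$ comes from the $i$th power of a faithful character of the torus of order $d+1$. Likewise $\chi_{2i}$ comes from the $i$th power of one of the torus of order $d$. So in each row the characters listed are permuted cyclically.

This excludes $a_7$ for $p=13$, since the shifts of $(0,6,10)$ do not occur. It also shows that the first three types for $p=13,17,19,29$ are Galois conjugates, as are the first two for $p=31$. We therefore need only consider the following types, all distinguished:
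\begin{equation}\label{cases}
\begin{array}{c|ccccccccc}
p&7&11&13&17&19&29&31&41&61\\\hline
&a_7&a_7&a_5&a_4,a_6&a_3,a_6&a_1,a_4&E_8,a_1,a_2,a_3&E_8,a_1,a_2&E_8
\end{array}
\end{equation}

\section{Lifting}\label{lifting}
Fix one of the cases in (\ref{cases}), and put $\bar\rho=\varphi|_H$. By Section~\ref{good}(a)--(c), $\bar\rho$ is irreducible with centralizer $A$. By (\ref{tilt}), $\g_k^H=0$. Call conjugation by the kernel of $G(\OO)\to G(k)$ \emph{strict}, and let $D$ be the set of strict classes of lifts of $\bar\rho$.

If an element of $G(K)$ conjugates one lift to another, then it lies in $G(\OO)$. For otherwise its Cartan decomposition would put $\bar\rho(H)$ in a proper parabolic subgroup. Hence the classes of embeddings of this type correspond to the orbits of $A$ on $D$. As $\g_k^H=0$, the centralizer of a lift is isomorphic to its stabilizer in $A$.

\subsection{Cohomology}
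The Sylow $p$-subgroups of $H$ intersect trivially, so $H^i(H,\g_k)=H^i(B,\g_k)$ for $i>0$. For $j<d$, the group $H^1(B,L(2j))$ is zero unless $j=d-1$, and $H^2(B,L(2j))$ is zero unless $j=1$. In those cases they have dimension $1$. So $H^1(H,\g_k)$ and $H^2(H,\g_k)$ have dimensions
$$h_1=n_{d-1},\qquad h_2=n_1.$$

\begin{lemma}\label{defs}
\begin{itemize}
\item[(i)] If $h_1=h_2$, then $D$ is non-empty.
\item[(ii)] Let $M$ be a smooth closed subgroup of $G_\Lambda$ with $\bar\rho(H)\le M(k)$ and $H^1(H,\g_k/\Lie M_k)=0$. Then every lift is strictly conjugate into $M$.
\item[(iii)] Restriction is a bijection from $D$ to the set of strict classes of lifts of $\bar\rho|_B$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The universal deformation ring $R$ of $\bar\rho$ is a quotient of $\Lambda[[t_1,\dots,t_{h_1}]]$ by $h_2$ relations, so $\dim R\ge1$. Irreducibility is an open condition, and by Theorem~\ref{extend} there are only finitely many classes of irreducible homomorphisms $H\to G(k)$. So $\dim R/pR=0$. Thus $R$ is finite over $\Lambda$ and has a point in $\OO$.

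For the other parts, work over a finite extension of $\Lambda$, with uniformizer $\pi$.

(ii) If a lift lies in $M$ modulo $\pi^n$, the obstruction to conjugating it into $M$ modulo $\pi^{n+1}$ lies in the given cohomology group.

(iii) Restriction is injective on $H^2$ and surjective on $H^1$. So a lift of $\bar\rho|_B$ extends to $H$, one power of $\pi$ at a time.

Now let $\rho$ be a lift. We have $\dim\g_k^B=m_d$. The $m_d$ Steinberg summands lift, so $\dim\g_K^B=m_d$ as well. Hence the centralizer of $\rho(B)$ is smooth at the identity. Suppose that $\rho'$ agrees with $\rho$ on $B$, and on $H$ modulo $\pi^n$. Their difference is a cocycle vanishing on $B$, so it is the coboundary of some $v\in\g_k^B$. By smoothness, we can remove it by conjugating by an element centralizing $\rho(B)$. In the limit $\rho'$ is strictly conjugate to $\rho$.
\end{proof}

\subsection{Moving to a slice}
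Put $\tau(t)=\varphi(\mathrm{diag}(t,1))$. We may assume that $\tau$ is defined over $\Lambda$ and that $\bar\rho(s_0)=\tau(r)$. It gives a grading $\g=\bigoplus_{|i|<2d}\g(i)$. Let $e\in\g(1)$ be a lift to $\Lambda$ of the tangent vector to $\varphi(x(t))$, where $u=\varphi(x(1))$. Over $k$, and so over $\Lambda$, the map $\ad e:\g(i-1)\to\g(i)$ is surjective for $i>0$ and split injective for $i\le0$. For $j\ge0$ choose a complement $V_j$ to its image in $\g(-j)$. This has rank $m_j$.

Write $[i]\in\ZZ_p$ for the Teichm\"uller lift of $i\in\FF_p$, and put $\theta=\tau([r])$. Let $\g_0$ and $\g_1$ be the eigenspaces of $\theta$ with eigenvalues $1$ and $[r]$. Set
$$V=V_{d-1}\oplus V_{2d-1},\qquad\Sigma=e+V.$$
Then $\g_1=[\g_0,e]\oplus V$, so $\Sigma$ is a Slodowy slice in $\g_1$. The kernel of $\ad e$ on $\g_0$ has rank $m_d$, so
\begin{equation}\label{dims}
\dim\g_1-\dim V=\dim\g_0-m_d.
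\end{equation}

The Killing form is unimodular over $\ZZ_p$. It gives a $G$-equivariant left inverse $\pr:\operatorname{End}\g\to\g$ of $\ad$. For $Y\in\g$, and for $x\in G$ of order $p$, define
$$Y^{(p)}=\pr\bigl((\ad Y)^p\bigr),\qquad\lg x=-\sum_{i\in\FF_p^\times}[i]^{-1}\pr(\Ad x^i).$$
Then $\lg x^i=[i]\lg x$. Also $\lg u=e$ over $k$. Indeed $\Ad u^i=\sum_n i^nE_n$, where $E_n$ has degree $n$ and $E_1=\ad e$. Only the terms with $n\equiv1\pmod{p-1}$ survive, and $\g(n)=0$ for $n\ge p$.

Over $K$, write $x=\lambda(\zeta)$, where $\lambda$ is a cocharacter of a maximal torus $T$ and $\zeta$ is a fixed primitive $p$th root of unity. Evaluating on root spaces gives
$$\lg x=\gamma X,\qquad X\in X_*(T)\otimes\ZZ_p,\qquad X\equiv\lambda\pmod p,$$
where $\gamma=-\sum[i]^{-1}\zeta^i\ne0$ is a Gauss sum. Thus $x$ acts as $\zeta^n$ on the $n$-eigenspace of $\ad X$, so $X$ determines $x$. Moreover $X$ and $x$ have the same centralizer, and $X^{(p)}\equiv X\pmod p$.

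\subsection{Counting the lifts}
\begin{lemma}\label{bezout}
If $p\ne13,17$, then $|D|\le2^{h_1}$.
\end{lemma}
\begin{proof}
Conjugate a lift strictly so that $s_0$ maps to $\theta$, and let $x$ be the image of $x_0$. Then $X$ and $X^{(p)}$ lie in $\mathfrak z\cap\g_1$, where $\mathfrak z$ is the centre of $\g^x$.

We claim that this space has dimension $1$. The action of $\theta$ on $\mathfrak z$ is rational, so it suffices that $\dim\mathfrak z$ be less than twice the degree of the $d$th cyclotomic polynomial. This is clear for $p\ge19$. For $p=11$ it holds because $x$ is not regular. For $p=7$ it holds because $\dim\g^x\ge36$ forces $\dim\mathfrak z\le3$.

Hence $X^{(p)}\in(1+p\ZZ_p)X$. Rescaling $X$ by an element of $1+p\ZZ_p$, we get $X^{(p)}=X$. The element $Y=\gamma X$ still determines $x$, lies in $\g_1(\OO)$, and reduces to $e$. By Hensel's lemma, a strict conjugation centralizing $\theta$ moves it into $\Sigma$. So Lemma~\ref{defs}(iii) gives an injection from $D$ to the set of zeros in $\Sigma(K)$ of
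$$F(Y)=Y^{(p)}-\gamma^{p-1}Y.$$

The zeros so obtained are isolated. For the derivative of $F$ at $Y$ kills $[\g,Y]$. On $\g^x$ it is $\gamma^{p-1}$ times
$$Z\mapsto p\pr\bigl((\ad X)^{p-1}\ad Z\bigr)-Z,$$
which is congruent to $-1$ modulo $p$ in a Chevalley basis for $T$. So its kernel on $V$ is $[\g_0,Y]\cap V$. Now $[\g_0,Y]+V=\g_1$, and $\dim[\g_0,Y]=\dim\g_0-\dim\g_K^B=\dim\g_0-m_d$. By (\ref{dims}) the intersection is zero.

It remains to bound the number of isolated zeros. Write a general point of $\Sigma$ as $Y=e+v+v'$, with $v\in V_{d-1}$ and $v'\in V_{2d-1}$. Since $F(Y)$ commutes with $Y$, and $\ad e$ is injective in negative degrees, $F(Y)$ vanishes as soon as its components of non-negative degree do. These have degrees $d+1$ and $1$, and give the equations
$$\delta(v)=0,\qquad\delta(v')+P(v)=\gamma^{p-1}e.$$
Here $P$ is quadratic, and $\delta$ is the derivative of $Y\mapsto Y^{(p)}$ at $e$.

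Modulo $p$ we have $\delta=(\ad e)^{p-1}$, by Jacobson's formula. For $d<j<2d$, the module $T(2j)$ has two Jordan blocks of size $p$ under $e$, generated in degrees $-j$ and $j-2d$. So by (\ref{tilt}), $\delta$ is injective on $V_{2d-1}$ and has rank at least $m_{d+1}$ on $V_{d-1}$. After eliminating $v'$ we are left with quadratic equations in at most $m_{d-1}-m_{d+1}=h_1$ variables. B\'ezout's theorem completes the proof.
\end{proof}

\subsection{One more lift}\label{extra}
For $p=31$ and type $a_3$ we have $h_1=1$ and $h_2=2$, so we construct a lift directly. By (\ref{dims}), $\dim\g_1=\dim\g_0+1$. The nilpotent elements of $\g_1(k)$ form finitely many orbits under $C_G(\theta)$, and the conjugates of $\Sigma$ are dense. So some $Y\in\Sigma(\Lambda)$ has non-nilpotent reduction. The semisimple part of this reduction is an eigenvector, with eigenvalue of order $15$, for an element of the Weyl group. It is therefore regular \cite{Spr}.

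So $Y$ centralizes a unique maximal torus $T$ over $\Lambda$, and spans the $[r]$-eigenspace of $\theta$ on $\Lie T$. Write $Y=cX$, with $c$ a unit and $X\in X_*(T)\otimes\ZZ_p$. The element $x=\zeta^X$ of $T(\OO)$ has order $p$, satisfies $\theta x\theta^{-1}=x^r$, and acts on $\g$ as
$$\sum_n\binom{\ad X}{n}(\zeta-1)^n.$$
The operator $\binom{\ad X}{n}$ is integral, has degree at most $n$, and has top component $(\ad e)^n/c^nn!$. Hence the conjugate of $x$ by $\tau(c/(\zeta-1))$ is integral, with the same reduction as $\exp(\ad e)$.

This reduction is $u$. For the reductions of $\exp(t\ad e)$ and $\varphi(x(t))$ are $\tau$-equivariant homomorphisms with the same derivative. They could first differ only in a degree $p^i>1$, where $\g$ is zero. Thus $\bar\rho|_B$ lifts, and $D\ne\emptyset$ by Lemma~\ref{defs}(iii).

\section{Proof of the main theorem}\label{finale}
\subsection{Analysing the cases}\label{analysis}
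We go through the list (\ref{cases}).

\emph{Type $a_7$, with $p=7$ or $11$.} Here $h_1=4$ or $6$, so $|D|\le64$. Therefore $A=S_5$ has no regular orbit on $D$.

\emph{Type $a_6$, with $p=17$ or $19$.} Here $h_1=1$, so an element of order $3$ in $A=S_3$ acts trivially on $H^1$. Lift it to $G(\Lambda)$. By Lemma~\ref{defs}(ii), every lift of $\bar\rho$ is conjugate into its centralizer.

\emph{Type $a_4$, with $p=17$ or $29$.} Now $\varphi$ is principal in $D_8$. The exponents $1,3,5,7,7,9,11,13$ of $D_8$ account for the whole of $h_1=1$. So every lift is conjugate into $D_8$, and centralizes an involution.

In all other cases $D\ne\emptyset$, by Lemma~\ref{defs}(i) or Section~\ref{extra}. Also $h_1\le1$, so $|D|\le2$ if $p\ne13$.

For $p=13$ and type $a_5$, the weights show that $\varphi$ is the diagonal principal homomorphism into $G_2\times F_4$. The summands $\mathfrak f_4$ and $7\otimes26$ of $\g$ both have $n_5=0$. So every lift is conjugate into $G_2\times F_4$, with a unique component in $F_4$. There is just one class of subgroups $\PSL_2(13)$ in $G_2(\CC)$ \cite{CW}, so there are at most two components in $G_2$. Again $|D|\le2$.

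\emph{Type $a_5$ with $p=13$, and type $a_3$ with $p=19$ or $31$.} Here $A=\langle z\rangle$ has order $2$. In the first case $C_G(z)=D_8$, and its natural module restricts to $L(12)\oplus L(2)$. As $L(12)$ is projective, a lift fixed by $z$ would give a non-trivial $3$-dimensional complex representation of $\SL_2(13)$. In the other cases $C_G(z)=E_7A_1$, with $\varphi$ principal in both factors. A fixed lift would then embed $H$ in $\PGL_2(\CC)$. So $D$ is a single regular orbit, and there is one class of embeddings, with trivial centralizer. Being unique, it is fixed by the outer automorphism of $H$. Hence $N_G(H)=\PGL_2(p)$.

\emph{Type $E_8$, with $p=31$.} Here $A=1$ and $h_1=0$, so $|D|=1$ and $N_G(H)=\PGL_2(31)$.

\emph{The remaining cases.} These have $A=1$, and we claim that $N_G(H)=H$. For $p=29,41,61$ this holds because $p-1$ divides none of the degrees. Let $p=31$, with type $a_1$ or $a_2$. Then $x_0$ is regular, and an element of order $30$ in $\PGL_2(31)$ normalizing $\langle x_0\rangle$ would lift a Coxeter element. Its centralizer would have dimension $8$. But its reduction lies in the image of $\tau$, whose centralizer has dimension $10$ or $12$. So in each case the outer automorphism interchanges two lifts, and there is one class of subgroups.

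Restoring the Galois conjugates from Section~\ref{galois}, we obtain exactly the classes in (\ref{answer}).

\subsection{Proofs}
A subgroup of $G$ is \emph{Lie primitive} if it lies in no proper closed subgroup of positive dimension.

\begin{theorem}\label{main}
Let $p\ge7$ be prime. Let $G=E_8$ over an algebraically closed field of characteristic $0$, or of characteristic $\ell\ge7$ not dividing $|\PSL_2(p)|$. The conjugacy classes of subgroups $H\cong\PSL_2(p)$ with $C_G(H)=1$ are those listed in \textup{(\ref{answer})}. In each case $N_G(H)$ is Lie primitive, and so is $H$ if $p\ne13$.
\end{theorem}
\begin{proof}
The classification in characteristic $0$ has just been completed. Reduction modulo $\ell$ is a bijection on classes of embeddings, and preserves Brauer characters (see Larsen's appendix to \cite{GR31}). It preserves finite centralizers, by the argument at the start of Section~\ref{lifting} applied at $\ell$.

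Suppose that $H$ lies in a maximal positive-dimensional subgroup $M$. As $H$ is completely reducible and $C_G(H)=1$, this is not parabolic. By \cite{LS04}, $|M:M^\circ|$ has no prime divisor greater than $7$, so $H\le M^\circ$. Moreover $M^\circ$ has non-trivial centre, or has a factor $A_1$ or $B_2$, or else $M=G_2\times F_4$.

Since $C_G(H)=1$, the centre is trivial and $H$ maps non-trivially to every factor. The least degree of a non-trivial projective representation of $H$ is $d\ge6$. So $M=G_2\times F_4$ and $p=13$. Finally, $\PGL_2(13)$ has no faithful representation of degree $7$, so it does not lie in $M$.
\end{proof}

\begin{theorem}\label{finite}
\begin{itemize}
\item[(i)] Let $p\in\{13,19,29\}$, and let $\ell\ge11$ be a prime other than $p$. In each row below let $q$ be the least power $\ell^f$, $f\ge1$, satisfying the condition. Then $E_8(q)$ has exactly three classes of maximal subgroups of the shape shown.
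$$\begin{array}{ll}
\PGL_2(13)&q\equiv\pm1\pmod7\\
\PGL_2(19)&q\equiv\pm1\pmod9\\
\PSL_2(29)&q\equiv\pm1\pmod7\text{ and }q\text{ is a square modulo }29
\end{array}$$
\item[(ii)] Let $q$ be a power of a prime $\ell\ge7$. Let $Y$ be a maximal subgroup of an almost simple group with socle $E_8(q)$. Suppose that $Y$ has socle $H\cong\PSL_2(p)$, where $p\ge7$ and $\ell\nmid p^2-1$. If $\ell\ne p$, then $H$ is one of the subgroups in \textup{(\ref{answer})}. If $\ell=p$, then $p\ge23$ and $H$ lies in one of the known maximal subgroups $A_1$ of $E_8$.
\end{itemize}
In particular, if $\ell\ge7$ then no such $Y$ has socle $\PSL_2(7)$, $\PSL_2(11)$ or $\PSL_2(17)$.
\end{theorem}
\begin{proof}
Let $G=E_8(\overline{\FF}_\ell)$, and let $\sigma$ be the $q$-power Frobenius map.

(ii) By maximality, any non-trivial proper subgroup of $G_\sigma$ normalized by $Y$ is normal in $Y$, and so contains $H$. Hence $C_G(H)_\sigma=1$, and so $C=C_G(H)$ is finite. Also $H$ is completely reducible, since otherwise the same remark applies to the unipotent radical of its optimal parabolic subgroup.

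If $\ell=p$, then $H$ lies in a good $A_1$ by Theorem~\ref{extend}, and $C=A$ is one of the groups in Table~\ref{even}. Every automorphism of $S_2$, $S_3$ or $S_5$ fixes a non-trivial element, so $A=1$. The class is therefore $E_8$, $E_8(a_1)$ or $E_8(a_2)$, and $p\ge23$. These give the three maximal subgroups $A_1$ of \cite{LS04}.

Now let $\ell\ne p$, and suppose $C\ne1$. By Sections~\ref{types} and~\ref{lifting}, $C$ embeds in one of the groups $A$. It fixes $e$ in characteristic $p$, and its order divides $120$, so $\g^C\ne0$ in characteristics $0$ and $\ell$ as well. Thus $M=C_G(C)^\circ$ is a non-trivial proper reductive subgroup, invariant under $Y$ and $\sigma$. Then $H\le M_\sigma\le Y$. This is absurd, as $M_\sigma$ is abelian or has order divisible by $\ell$.

(i) The classes of embeddings with trivial centralizer are distinguished by their characters. This follows from Section~\ref{galois}, together with the fact that for $p=29$ exactly one exceptional character occurs. The condition on $q$ says precisely that these characters are invariant under $\sigma$. By Lang's theorem, each of the three classes of subgroups $H$ gives one class in $G_\sigma$. Since $C_G(H)=1$, we have $N=N_G(H)\le G_\sigma$. By (ii) there are no other candidates.

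Let $Y$ be a maximal subgroup of $G_\sigma$ containing $N$. By \cite[Theorem~8]{LSsurvey} and $\ell\ge11$, one of the following holds.
\begin{itemize}
\item $Y$ lies in a proper positive-dimensional subgroup. This contradicts Theorem~\ref{main}.
\item $Y$ is a subfield subgroup. This contradicts the minimality of $q$.
\item $Y$ is an exotic local subgroup or Borovik's group. Their orders are prime to $p$.
\item $Y$ has socle $\PSL_2(\ell^a)$, which does not contain $H$.
\item $Y$ has as socle one of the non-generic simple groups of \cite{LS99}.
\end{itemize}
In the last case, the only socle that could contain $H$ properly is $G_2(3)$, with $p=13$. But $G_2(3)$ has a single class of elements of order $7$, and the character of $H$ is irrational on such elements. So $Y$ has socle $H$, and $Y=N$.
\end{proof}

\end{document}
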